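# Kink Dynamics in a Non-Autonomous Sine-Gordon Model for Arbitrary Finite-Energy Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** A two-variable description of kink motion is proved for the sine-Gordon model with coefficients that vary on a long space-time scale $1/\varepsilon$. When only the critical current is modulated, the description holds for every finite-energy initial condition. Up to times of order $1/\varepsilon$, all $2\pi$ jumps of the field follow geodesics, whatever radiation, breathers or other kinks they meet. If the real Lax eigenvalues are simple, the position error is a bounded number of kink widths. With a variable gradient coefficient, damping and bias, the description is proved for multi-kinks through all collisions. A perturbation of small fixed size $\delta$ then shifts the limiting trajectories by only $O(\delta^4)$.

**Collective-coordinate models treat a kink as a particle. They are usually tested, and justified, on a kink prepared so that it emits almost no radiation. A fluxon injected into a Josephson junction need not be so clean: it may have the wrong width, carry a breather or cross other fluxons. This paper shows that such preparation is unnecessary when the critical current varies slowly. The shape parameter of the usual ansatz is replaced by an eigenvalue of the Lax operator. This eigenvalue is defined for any field, and it obeys the particle equation even when the field looks nothing like a single kink.**

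## 1. Introduction

In a long Josephson junction a sine-Gordon kink carries one flux quantum, and modulating the junction offers a way to steer it. Dobrowolski, Gatlik, Bryłowska and Kevrekidis [1] constructed a position–width model for this setting and found close numerical agreement with the field equation. Related models were tested in [2, 3]. The comparisons in [1] concern one kink, with initial data chosen to suppress radiation, and provide no error bound.

The particle law goes back to the formal perturbation theories of McLaughlin and Scott [4], Kaup and Newell [5], and Karpman and Maslov [6]. The last two follow the Lax eigenvalues. A variable spectral parameter for nonuniform media appears in [7], and integrable variable-mass sine-Gordon models in [8]. Rigorous results include those of Stuart [9] and Mashkin [10] for one kink, Stuart's geodesic theorem for non-topological solitons [11], and the two-soliton theorem for mKdV in [12]. These results start from data that approach a soliton configuration as the perturbation tends to zero. For constant coefficients, soliton resolution was proved for generic weighted data in [13].

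Here we prove the leading-order form of the model of [1] and remove its restriction on the data.

- **Theorem 1** treats any slow modulation $g(t,x)$ of the potential term. It covers all finite-energy data, with no smallness, weighted decay or genericity assumption.
- **Theorem 2** treats the full equation of [1]. It covers any number of colliding kinks, with small radiation that does not vanish as $\varepsilon\to0$.

We know of no earlier result of either kind for this model. Three tools are adapted from elsewhere: the splitting of a transmission coefficient over separated profiles [15], the Bäcklund transformation near a soliton [16], and virial identities for small waves [17].

Section 2 defines the system. Section 3 constructs the spectral coordinates and proves Theorem 1. Section 4 adds the remaining terms and proves Theorem 2. Section 5 concludes, and the Appendix contains the estimates for the Lax equation.

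## 2. System description

For fixed $T$ and $0\le t\le T/\varepsilon$, consider on the line

$$\phi_{tt}+\varepsilon\eta_0\phi_t-(\mathcal F(\varepsilon x)\phi_x)_x+g(\varepsilon t,\varepsilon x)\sin\phi=-\varepsilon\Gamma_0(\varepsilon t,\varepsilon x).\tag{1}$$

The coefficients are smooth and bounded with all derivatives, and $\mathcal F,g$ have positive lower bounds. Their modulation amplitudes need not be small. We normalize $\mathcal F(0)=1$. Since propagation speed is finite, we take $\Gamma_0$ with bounded spatial support.

The *datum* $(\phi_0,\phi_1)=(\phi,\phi_t)|_{t=0}$ is independent of $\varepsilon$ and has finite energy: $\phi_0',\ \sin(\phi_0/2),\ \phi_1\in L^2$.

Put $y=\int_0^x\mathcal F^{-1/2}dx$, $\tau=\varepsilon t$, $\xi=\varepsilon y$, and

$$m=\sqrt g,\qquad \ell=\log m,\qquad b=\partial_\xi\log\sqrt{\mathcal F}.$$

Add $\varepsilon\Gamma_0/g$ to $\phi$, a change of size $O(\varepsilon^{1/2})$ in the energy norm $H^1\times L^2$. Then

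$$\phi_{tt}-\phi_{yy}+m^2\sin\phi=\varepsilon f,\qquad f=-\eta_0\phi_t+b\phi_y-\Gamma_0(1-\cos\phi)+O_{L^2}(\varepsilon^{1/2}).\tag{2}$$

The last term is absent if $\Gamma_0=0$. The new initial data converge to the datum in the energy norm.

Let $e=\frac12\phi_t^2+\frac12\phi_y^2+m^2(1-\cos\phi)$ and $E=\int e\,dy$. By Gronwall's inequality, $E$ and $\|f\|_2$ are bounded uniformly in $\varepsilon$. By its local version, the energy in $|\xi|\ge T+1$ tends to zero.

For each $\varepsilon$ we may assume that $\phi$ is smooth and equals a vacuum outside a bounded set. By continuous dependence, this can be arranged with a change of less than $\varepsilon$ in the energy norm.

The effective model for a kink of charge $q$, position $\xi$ and rapidity $\theta$ is

$$\frac{d\xi}{d\tau}=\tanh\theta,\qquad \frac{d\theta}{d\tau}=-\ell_\xi-\ell_\tau\tanh\theta+\Phi_q,\qquad \Phi_q=-b-\eta_0\tanh\theta+\frac{\pi q\Gamma_0}{4m\cosh\theta}.\tag{3}$$

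This is the slow limit of the model in [1]. At leading order the Lagrangian there is $-4\sqrt{\mathcal Fg}\,[\gamma^{-1}+\gamma(1-\dot x_0^2/\mathcal F)]$, which is stationary at $\gamma=\cosh\theta$. When $\Phi_q=0$, (3) describes the timelike geodesics of $g\,(d\tau^2-d\xi^2)$.

## 3. Non-Dissipative Case

Sections 3.1 and 3.2 keep $f$ general, for later use.

### 3.1 Effective description

Let $\sigma_1,\sigma_3$ be Pauli matrices, $J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}$ and $\Sigma(\alpha)=\cos\alpha\,\sigma_3+\sin\alpha\,\sigma_1$. The standard Lax pair [14], in real form, is

$$U=\tfrac14\phi_tJ+A_++A_-,\qquad V=\tfrac14\phi_yJ-A_++A_-,\qquad A_\pm=\tfrac m4e^{\pm\theta}\Sigma(\pm\phi/2).$$

Put $\kappa=\frac m2\cosh\theta$ and $\nu=-\frac m2\sinh\theta$. The diagonal parts of $U$ and $V$ are $\kappa\cos(\phi/2)\sigma_3$ and $\nu\cos(\phi/2)\sigma_3$. Their off-diagonal parts lie in $L^2$.

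We let the spectral parameter vary: $\theta=\lambda+h(\tau,\xi)$. Here $|\mathrm{Im}\,\lambda|<\pi/2$, and $h$ is real, smooth and bounded with its derivatives. The relations $[J,\Sigma]=2\Sigma'$ and $[\Sigma(\alpha),\Sigma(\alpha')]=2\sin(\alpha-\alpha')J$ give

$$\partial_tU-\partial_yV+[U,V]=\varepsilon W,\qquad W=\omega_1U_\theta-\omega_2V_\theta+\tfrac14fJ,\tag{4}$$

where $\omega_1=h_\tau+\ell_\xi$ and $\omega_2=h_\xi+\ell_\tau$.

The key observation is that $W=\partial_zU|_{z=0}$ for the deformation

$$(\theta,m,\phi_t)\mapsto(\theta+z\omega_1,\ me^{z\omega_2},\ \phi_t+zf).\tag{5}$$

Likewise $\partial_t\kappa-\partial_y\nu=\varepsilon\,\partial_z\kappa$.

Fix a strip $\mathbb S=\{|\mathrm{Im}\,\lambda|<\sigma\}$, with any $\sigma<\pi/2$. The following lemma is proved in the Appendix.

**Lemma 1.** *Consider a finite-energy state, and let $\Delta\phi=\phi(+\infty)-\phi(-\infty)$.*

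*(a) The equations $p_y=(U-\kappa)p$ and $r_y=(U+\kappa)r$ have bounded solutions, unique up to factors. Normalize them so that $p(-\infty)$ and $r(+\infty)$ are coordinate unit vectors. They are holomorphic in $\lambda$, in small $z$, and under small $H^1\times L^2$ changes of the state. They are bounded locally uniformly in $\lambda$, in terms of bounds for $E$, $\|f\|_2$, $h$, $\omega_i$ and $m^{\pm1}$.*

*(b) The determinant $a=\det(p,r)$ is independent of $y$. For $\partial=\partial_\lambda$ or $\partial_z$,*
$$\partial a=\int\det((\partial U-\partial\kappa)p,r)\,dy.$$

*(c) In $\mathbb S$, $|a|\ge\frac12$ for large $|\mathrm{Re}\,\lambda|$, uniformly under the same bounds.*

*(d) For real $\lambda$ with $a\ne0$, let $\Omega$ be the total angle through which $p$ turns along the line. It is locally constant and equals $\pm\Delta\phi/4$ near $\lambda=\pm\infty$. It jumps by $\pm\pi$ at a zero of odd order and does not jump at a zero of even order.*

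For constant $m$ and $h=0$, call the zeros of $a$ *eigenvalues*. The *charge* of a real eigenvalue is the jump of $\Omega/\pi$ there. By (c) and (d), there are finitely many real eigenvalues, and their charges sum to $\Delta\phi/2\pi$.

A kink of rapidity $\theta_0$ has $a=\pm\tanh\frac{\lambda-\theta_0}2$. A multi-kink with distinct rapidities $\theta_j$ has the product of these factors and energy $8m\sum\cosh\theta_j$ [14]. Non-real eigenvalues correspond to breathers.

Let $\theta_j$ and $q_j$ be the real eigenvalues and charges of the datum, with mass $m(0,0)$. Let $(\xi_j(\tau),\theta_j(\tau))$ solve (3) from $(0,\theta_j)$. The effective model predicts the staircase

$$H(t,y)=\phi_0(-\infty)+2\pi\sum_jq_j\,\mathbf 1_{\{y>\xi_j(\varepsilon t)/\varepsilon\}}.\tag{6}$$

Misplacing one jump by a distance $d$ costs $4\pi^2d$ in squared $L^2$ norm. Thus $\|\phi-H\|_2^2$ measures the position error, while the kinks travel distances of order $1/\varepsilon$.

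We next compute the evolution of $a$. By (4), both $p_t-(V-\nu)p$ and $\varepsilon\partial_zp$ solve the same inhomogeneous equation in $y$. Both vanish far to the left, so they agree. The same argument applies to $r$. Hence

$$p_t=(V-\nu)p+\varepsilon\partial_zp,\qquad r_t=(V+\nu)r+\varepsilon\partial_zr,\qquad a_t=\varepsilon\partial_za.\tag{7}$$

By Cauchy's estimates the $z$-derivatives are bounded. In particular, **$a$ varies only on the slow time scale, however large the field is.**

For a disc $D$ with $\bar D\subset\mathbb S$ and $a\neq0$ on $\partial D$, define

$$\langle M\rangle=\frac1{2\pi i}\oint_{\partial D}\frac{\det(Mp,r)}a\,d\lambda.$$

Let $n$ be the number of zeros in $D$ and $\Lambda$ their sum. The argument principle, Lemma 1(b) and (7) give

$$n=\int\langle U_\theta\rangle\,dy,\qquad \frac{d\Lambda}{d\tau}=-\int\langle W\rangle\,dy.\tag{8}$$

### 3.2 The spectrum in the slow limit

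Let $\varepsilon_k\to0$, $\varepsilon_kt_k\to\tau$ and $\varepsilon_ky_k\to\xi$. By the energy bound and (2), a subsequence of $\phi(t_k+s,y_k+y)$ converges locally uniformly modulo $4\pi$. Its first derivatives converge weakly at each $s$. The limit is a finite-energy solution of the unperturbed equation with mass $m(\tau,\xi)$. We call it a *profile at $\xi$*.

**Lemma 2.** *Along a subsequence there are finitely many centres $y_k^i$, with diverging mutual distances and profiles at $\xi^i\in[-T-1,T+1]$, such that:*

*(a) At time $t_k$, after bounded neighbourhoods of the centres are removed, $\phi$ is within bounded $L^2$ distance of a vacuum on each remaining interval.*

*(b) $a(t_k,\cdot)\to a_\infty\not\equiv0$. The zeros of $a_\infty$ in $\mathbb S$, with multiplicity, are the numbers $\theta-h(\tau,\xi^i)$, where $\theta$ is an eigenvalue of profile $i$. At a real $\lambda$ with $a_\infty\ne0$, $\Omega$ is eventually the sum of the profile angles at $\lambda+h(\tau,\xi^i)$.*

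*(c) Let $a_\infty\ne0$ on $\partial D$, let $M\in\{U_\theta,V_\theta,fJ\}$, and let $\chi(\tau,\xi)$ be bounded and continuous. At time $t_k+s$, for each fixed $s\ge0$,*
$$\int\chi\langle M\rangle\,dy\to\sum_i\chi(\tau,\xi^i)\int\langle M\rangle_i\,dy,$$
*where $\langle M\rangle_i$ is formed from profile $i$ with frozen coefficients. At all times, $\int|\langle M\rangle|\,dy\le C/\min_{\partial D}|a|$.*

*The same centres serve any uniformly bounded countable family of functions $h$. Profiles centred at diverging distance from them have no eigenvalue in $\mathbb S$.*

The proof is in the Appendix.

Take $h=\alpha\xi$, cut off outside $|\xi|\le T+2$, for all rational $\alpha\in[0,1]$. By (7) and Arzelà–Ascoli, along one subsequence all the functions $a(\tau/\varepsilon_k,\lambda)$ converge locally uniformly, to limits $a^\alpha(\tau,\lambda)$.

Let $\mu_\tau$ count, with multiplicity, the pairs $(\xi^i,\theta)\in\mathbb R\times\mathbb S$ of Lemma 2(b). Its image under $(\xi,\theta)\mapsto\theta-\alpha\xi$ counts the zeros of $a^\alpha(\tau,\cdot)$. All but finitely many of these projections are injective on a given finite set, so the images determine $\mu_\tau$. Thus $\mu_\tau$ is independent of $t_k$ and of further subsequences.

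The same argument and Hurwitz's theorem show that $\mu_\tau$ is continuous in $\tau$, when tested on compactly supported continuous functions. The measure $\mu_0$ consists of the eigenvalues of the datum, placed at $\xi=0$.

To find how these points move, we average over the fast time.

**Lemma 3.** *Let $G_k(t)$ be real and uniformly bounded for $\varepsilon_kt$ in a compact interval. Suppose that every sequence $t_k$, at diverging distance from the right endpoint, has a subsequence with*
$$\limsup_{S\to\infty}\ \limsup_k\ \frac1S\int_0^SG_k(t_k+s)\,ds\le c.$$
*Then every weak limit of $G_k(\tau/\varepsilon_k)$ is at most $c$.*

*Proof.* Otherwise, for some $c'>c$, the primitive of $G_k-c'$ increases by an amount of order $1/\varepsilon_k$ over some subinterval. Let $t_k$ minimize the primitive on that subinterval. Its distance to the right endpoint diverges, and all forward averages from $t_k$ within the subinterval are at least $c'$. This contradicts the hypothesis. ∎

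**Lemma 4.** *Suppose $a_\infty$ vanishes in $\bar D$ only at one interior point $\lambda_0$. Fix a profile $i$, and put $\theta=\lambda_0+h(\tau,\xi^i)$ and $v=\tanh\mathrm{Re}\,\theta$. The multiplicity of $\theta$ in this profile is independent of $s$, and*
$$\lim_{S\to\infty}\frac1S\int_0^S\!\!\int\langle V_\theta+vU_\theta\rangle_i\,dy\,ds=0.$$

*Proof.* By (7), a subsequence of the translates of $p,r$ converges locally uniformly in $(s,y,\lambda)$. The limits are bounded, and

$$\psi_-=e^{\kappa y+\nu s}p,\qquad \psi_+=e^{-\kappa y-\nu s}r$$

solve both $\psi_y=U\psi$ and $\psi_s=V\psi$.

Divide $p$ and $r$ by powers of $\lambda-\lambda_0$ so that neither vanishes at $\lambda_0$. They remain bounded by the maximum principle. Their determinant is independent of $(s,y)$, and its order $d$ at $\lambda_0$ is the multiplicity. If $d=0$, the residues vanish.

If $d\ge1$, there is a holomorphic $B(\lambda)$ with $B(\lambda_0)\ne0$ and $\psi_-=B\psi_+$ modulo $(\lambda-\lambda_0)^d$. This holds at one point and hence everywhere. We may therefore compute the residue using either $\psi_+$ alone or $\psi_-$ alone. Since $\mathrm{Re}(\kappa y+\nu s)=(\mathrm{Re}\,\kappa)(y-vs)$, for $M=U_\theta,V_\theta$ we obtain

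$$|\langle M\rangle_i|\le C\min\{1,\ (1+|s|+|y|)^{d-1}e^{-c|y-vs|}\}.$$

The $y$- and $s$-derivatives of $\det(\partial_\lambda\psi_-,\psi_+)$ are $\det(U_\theta\psi_-,\psi_+)$ and $\det(V_\theta\psi_-,\psi_+)$. Thus $\partial_s\langle U_\theta\rangle_i=\partial_y\langle V_\theta\rangle_i$, and

$$\frac d{ds}\int(y-vs)\langle U_\theta\rangle_i\,dy=-\int\langle V_\theta+vU_\theta\rangle_i\,dy.$$

The integral on the left is $O(\log^2(2+s))$, which proves the claim. ∎

**Proposition 5.** *Suppose that, on an interval of $\tau$, the restriction of $\mu_\tau$ to a fixed open set is one continuously moving point $(\xi(\tau),\theta(\tau))$ of multiplicity $n$. Then this point is locally Lipschitz in $\tau$, and*

$$\xi'=v:=\tanh\mathrm{Re}\,\theta,\qquad \theta'=-\ell_\xi-v\ell_\tau+\Phi.\tag{9}$$

*Here $\Phi$ is the weak limit of $-\frac1{4n}\int f\langle J\rangle\,dy$, with $D$ isolating the point.*

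*Proof.* Near a given time, choose two slopes $\alpha$ for which no other point has the same projection. Apply (8) to a small disc about each projection. Then $\Lambda\to n(\theta-\alpha\xi)$, with bounded derivative.

By Lemma 2(c), $\omega_1$ and $\omega_2$ may be evaluated at $\xi(\tau)$, with an error tending to zero uniformly in time. By the same lemma, the terms containing $f$ for the two slopes differ by $o(1)$. By Lemmas 3 and 4, $\int\langle V_\theta\rangle\,dy$ converges weakly to $-nv$. Therefore

$$(\theta-\alpha\xi)'=-\ell_\xi-v(\alpha+\ell_\tau)+\Phi$$

for both slopes. This is equivalent to (9). ∎

### 3.3 Evolution in a non-autonomous system

**Theorem 1.** *Let $\mathcal F\equiv1$ and $\eta_0=\Gamma_0=0$.*

*(a) For every finite-energy datum and every $T$,*
$$\lim_{\varepsilon\to0}\ \sup_{t\le T/\varepsilon}\ \varepsilon\,\|\phi(t)-H(t)\|_2^2=0.$$

*(b) If the real eigenvalues of the datum are simple, then for small $\varepsilon$,*
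$$\sup_{t\le T/\varepsilon}\|\phi(t)-H(t)\|_2\le C,$$
*with $C$ independent of $\varepsilon$.*

*Proof.* Here $f=0$. It suffices to argue along subsequences.

**Step 1: transport of the spectrum.** We claim that each point of $\mu_{\tau_0}$ locally follows (9) with $\Phi=0$, without splitting. We use induction on its multiplicity $n$.

By continuity, a small neighbourhood contains exactly $n$ points for $\tau$ near $\tau_0$. Suppose they do not all coincide at some such time. Follow them towards $\tau_0$ until the first time they all coincide. Until then each has multiplicity less than $n$, so each follows (9). But distinct solutions of (9) cannot meet. Hence the points always coincide, and Proposition 5 proves the claim.

The flow (9) preserves $\mathrm{Im}\,\theta$, so its trajectories stay in compact subsets of $\mathbb R\times\mathbb S$. Continuing forwards and backwards shows that $\mu_\tau$ is the image of $\mu_0$ under the flow. Its real points are therefore exactly $(\xi_j(\tau),\theta_j(\tau))$.

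**Step 2: the charges.** Near a given time, choose a slope and a real interval that isolate the projection of point $j$. At the endpoints $a\neq0$, so $\Omega$ is continuous in $t$ there. It takes discrete values and is therefore constant. By Lemma 2(b), the total charge of the profile eigenvalues at point $j$ is constant in $\tau$, and so equals $q_j$.

Take any sequence $t_k$. By Lemma 2(a), along a subsequence $\phi$ is within bounded $L^2$ distance of a staircase with jumps at the centres. Each jump is $2\pi$ times the total charge of the real eigenvalues of that profile. Centres carrying point $j$ lie at $\xi_j/\varepsilon+o(1/\varepsilon)$. This proves (a).

**Step 3: a simple real eigenvalue.** On a short interval of $\tau$, use

$$h=\theta_j(\tau)-\ell_\tau(\tau,\xi_j(\tau))\,(\xi-\xi_j(\tau))+c_0(\xi-\xi_j(\tau))^2,$$

cut off as before. Choose $c_0$ so that the graph of $h$ contains no other point of $\mu_\tau$. Finitely many such intervals cover $[0,T]$. By (3), $\omega_1=\omega_2=0$ on $\xi=\xi_j(\tau)$.

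By Lemma 2(b), $a$ has exactly one zero $\lambda(t)$ near $0$. It is real, it tends to zero uniformly, and $|\partial_\lambda a|\ge c$ there. By (7), $\dot\lambda=O(\varepsilon)$. At this zero $p$ and $r$ are parallel, so there is a unique $X(t)$ with

$$p=\pm\exp\Big(-2\int_X^y\kappa\Big)r.\tag{10}$$

The eigenfunction $\psi=\exp(\int_X^y\kappa)\,p$ satisfies $|\psi|\le Ce^{-c|y-X|}$. Since $\partial_\lambda a=\pm\int\det(U_\theta\psi,\psi)\,dy$, it is bounded below at some point within bounded distance of $X$. The equation $\psi_y=U\psi$ then gives $|\psi(X)|\ge c$.

Differentiate $\log|p|-\log|r|$ in time at the fixed point $y=X(t)$. Equations (7) and (10) give $2\kappa\dot X=-2\nu+O(\varepsilon)$, that is,

$$\dot X=\tanh(\lambda+h(\varepsilon t,\varepsilon X))+O(\varepsilon).$$

Equation (8), the decay of $\psi$ and $|\omega_i|\le C|\xi-\xi_j|$ give

$$|\dot\lambda|\le C\varepsilon(|\varepsilon X-\xi_j|+\varepsilon).$$

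Thus $Z=|\varepsilon X-\xi_j|+|\lambda|$ satisfies $\dot Z\le C\varepsilon(Z+\varepsilon)$. If $Z$ starts as $O(\varepsilon)$, it remains so.

**Step 4: joining the intervals.** Let tildes refer to the next interval, at a common time. Along any sequence, the profiles centred at $X$ and at $\tilde X$ both carry point $j$. Its multiplicity is one, so $X-\tilde X$ is bounded. The limits of $\psi$ and $\tilde\psi$ are nonzero multiples of each other.

Integrating $\partial_y\det(\psi,\tilde\psi)$ gives

$$\int\det((U-\tilde U)\psi,\tilde\psi)\,dy=0.$$

Since $|h-\tilde h|\le C\varepsilon(1+|y-X|)$, it follows that

$$(\lambda-\tilde\lambda)\Big[\int\det(U_\theta\psi,\tilde\psi)\,dy+o(1)\Big]=O(\varepsilon).$$

The bracket stays away from zero by simplicity, so $\tilde Z=O(\varepsilon)$. At $t=0$, the same comparison with the eigenfunction of the datum gives $Z=O(\varepsilon)$.

Hence the centre carrying point $j$ is always within $O(1)$ of $\xi_j/\varepsilon$. Step 2 now gives (b). ∎

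The spectral data are sometimes explicit.

**Corollary.** *In the setting of Theorem 1, let $\phi_1=0$. Let $\phi_0$ be any finite-energy function with values in $[0,2\pi]$ that runs from $0$ to $2\pi$. Then (b) holds with one jump, which follows the geodesic starting from rest.*

*Proof.* For real $\theta$, the equation $\psi_y=U\psi$ gives

$$(\psi_1\psi_2)_y=\tfrac m2\sinh\theta\,\sin(\phi_0/2)\,|\psi|^2.$$

A decaying solution therefore requires $\theta=0$. At $\theta=0$, both $p$ and $r$ are positive multiples of $(1,0)^T$. So $a=0$ and $\partial_\lambda a=-\frac m2\int\sin(\phi_0/2)p_1r_1\,dy\ne0$. ∎

Thus a front of any fixed width and energy follows the trajectory of the ideal kink, up to a bounded distance.

## 4. The System With Dissipation

### 4.1 Effective description of the system with dissipation

We restore $\mathcal F$, $\eta_0$ and $\Gamma_0$, and put $\beta=\sup(|b|+|\eta_0|+|\Gamma_0|)$. The force $\Phi$ in (9) can now depend on radiation near the kink. To control this radiation we use the energy balance

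$$\frac{dE}{d\tau}=\int P\,dy,\qquad P=2\ell_\tau m^2(1-\cos\phi)+f\phi_t.$$

On an exact kink,

$$\int P\,dy=\frac{8m_\tau}{\cosh\theta}+8m\sinh\theta\,\Phi_q.\tag{11}$$

This is also the derivative of $8m\cosh\theta$ along (3).

For a profile, write its time variable as $t$. Let $\mathbb E[G]$ be the limit of $S^{-1}\int_0^S\!\int G\,dy\,dt$ along any sequence $S\to\infty$ for which the averages in question converge. Derivatives of functions that stay bounded in $L^1$ have mean zero.

**Lemma 6.** *Let a profile have a real eigenvalue $\theta$ and energy $8m\cosh\theta+\varrho$. Then $\varrho\ge0$. If $\varrho$ is small, the following hold, with constants locally uniform in $m$ and $\theta$.*

*(a) At each time the profile is within $C\sqrt\varrho$, in the energy norm, of a kink of rapidity $\theta$ and charge $q=\pm1$. The eigenvalue $\theta$ is simple and is the only one in $\mathbb S$.*

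*(b) $-\frac14\mathbb E[f\langle J\rangle]=\Phi_q+O(\beta\varrho^2)$.*

*(c) $\mathbb E[P]$ differs from (11) by $O(\varrho)$.*

*Proof.* Put $v=\tanh\theta$, $\gamma=m\cosh\theta$ and $\zeta=(y-vt)\cosh\theta$. The rest-frame derivatives are

$$\partial_0=\cosh\theta\,\partial_t+\sinh\theta\,\partial_y,\qquad \partial_1=\sinh\theta\,\partial_t+\cosh\theta\,\partial_y.$$

The proof of Lemma 4 provides a real solution $\psi$ of both Lax equations that decays exponentially in $\zeta$. Write $\psi=\sqrt w\,(\cos\frac u4,\sin\frac u4)^T$. Abbreviate $s_\phi=\sin\frac\phi2$, $c_\phi=\cos\frac\phi2$, and similarly for $u$. The Lax equations become

$$\begin{aligned}\partial_1\phi-\partial_0u&=2m\,s_\phi c_u,&\qquad \partial_1w&=mw\,c_\phi c_u,\\ \partial_0\phi-\partial_1u&=2m\,c_\phi s_u,&\partial_0w&=-mw\,s_\phi s_u.\end{aligned}\tag{12}$$

This is the Bäcklund transformation, and cross-differentiation shows that $u$ also solves the sine-Gordon equation.

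Substitution gives $e(\phi)-e(u)=-4(\log w)_{yy}$. Since $(\log w)_y\to\mp\gamma$ at $\pm\infty$, the energy of $u$ equals $\varrho$. Hence $\varrho\ge0$.

**Part (a).** Shift $\phi$ and $u$ by a common multiple of $2\pi$, so that $(u,u_t)=O(\sqrt\varrho)$ in the energy norm. By (12),

$$\phi_y=2\gamma s_\phi+O_{L^2}(\sqrt\varrho),\qquad \phi_t=-v\phi_y+O_{L^2}(\sqrt\varrho).$$

The function $c_\phi$ vanishes at some point $X(t)$. Otherwise $\int s_\phi\phi_y\,dy=0$, and squaring the first relation would make the total energy $O(\varrho)$.

Let $K$ be the kink of rapidity $\theta$ with $K(X)=\phi(X)$. The difference $Y=\phi-K$ satisfies

$$Y_y=-\gamma\tanh(\gamma(y-X))\,Y+O(Y^2)+O_{L^2}(\sqrt\varrho),\qquad Y(X)=0.$$

The linear term damps in both directions away from $X$, so Duhamel's formula gives $\|Y\|_{H^1}\le C\sqrt\varrho$. Lemma 1 and Rouché's theorem complete (a).

**The weight $w$.** Since $\det(J\psi,\psi)=-w$ and $\det(U_\theta\psi,\psi)=-\frac14w(\phi_y-u_t)$, we have

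$$-\tfrac14\langle J\rangle=-\frac w{\mathcal N},\qquad \mathcal N=\int w(\phi_y-u_t)\,dy=2m\int w(\cosh\theta\,s_\phi c_u-\sinh\theta\,c_\phi s_u)\,dy.$$

Equation (12) implies $\partial_0(ws_\phi c_u)=\partial_1(wc_\phi s_u)$. Thus $\mathcal N$ is constant, and we scale $\psi$ so that $|\mathcal N|=1$. Multiplying the same identity by $\zeta$ gives

$$\mathbb E[wc_\phi s_u]=0.\tag{13}$$

Moreover $(\log w)_y=-\gamma\tanh(\gamma(y-X))+O(\sqrt\varrho)$. Hence $w(X)$ is comparable to $1$, and $w\le Ce^{-\gamma|y-X|/2}$. The decay of $w$ in $\zeta$ then shows that $X-vt$ is bounded.

**A virial estimate.** We claim that

$$\mathbb E[wu^2(1+|\partial_1\phi|)]\le C\varrho^2.\tag{14}$$

The integrand is localized in $\zeta$, so its mean may be computed in the rest frame, up to a fixed factor. In that frame $u$ has energy $O(\varrho)$, and the preceding bounds follow from (12) in the same way.

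Let $\chi=\mathrm{sech}(\zeta/L)$, and use the identities

$$\partial_0(\partial_0u\,\partial_1u)=\partial_1\big[\tfrac12(\partial_0u)^2+\tfrac12(\partial_1u)^2-m^2(1-\cos u)\big],$$
$$\partial_0(u\,\partial_0u)-\partial_1(u\,\partial_1u)=(\partial_0u)^2-(\partial_1u)^2-m^2u\sin u.$$

Multiply the first by a bounded primitive of $\chi^2$ and the second by $\chi^2$. Taking means and eliminating $(\partial_0u)^2$ gives

$$\mathbb E[\chi^2(\partial_1u)^2]=m^2\,\mathbb E[\chi^2(1-\cos u-\tfrac12u\sin u)]+O(\varrho/L).$$

The expression in parentheses is $O(u^4)$. Let $A$ be the time average of $\|\chi u\|_\infty^2$. Then $\mathbb E[(\partial_1(\chi u))^2]\le C\varrho(A+1/L)$.

Since $\|\chi u\|_\infty^2\le\|\chi u\|_2\|\partial_1(\chi u)\|_2$, we obtain $A^2\le C\varrho^2(A+1/L)$. Letting $L\to\infty$ and using the localization of $w$ proves (14).

**Part (b).** Write $\approx$ for equality up to $O(\varrho^2)$. Integration by parts and (12)–(14) give

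$$\mathbb E[w\,\partial_0\phi]=m\,\mathbb E[wc_\phi(2s_u-uc_u)]\approx0,$$
$$\mathbb E[w\,\partial_1\phi]=m\,\mathbb E[ws_\phi(2c_u+us_u)]\approx2m\,\mathbb E[ws_\phi]\approx\mathcal N/\cosh\theta.$$

Hence $\mathbb E[w\phi_y]\approx\mathcal N$ and $\mathbb E[w\phi_t]\approx-v\mathcal N$.

For the bias term, note that $s_\phi^2-\frac\pi4qs_\phi$ has zero integral over $\phi$ between the two vacua. So there is a smooth $G(\phi)$, defined near the range of the kink, with $(s_\phi G)'=s_\phi^2-\frac\pi4qs_\phi$. By (12),

$$\partial_1(wG)=2mwc_u(s_\phi G)'+wG'\partial_0u.$$

Two integrations by parts give

$$\mathbb E[wG'\partial_0u]\approx-\mathbb E[wG''u\,\partial_1u]=\tfrac12\mathbb E[u^2\partial_1(wG'')]\approx0.$$

Therefore

$$\mathbb E[w(1-\cos\phi)]\approx\frac{\pi q}2\,\mathbb E[ws_\phi]\approx\frac{\pi q\,\mathcal N}{4m\cosh\theta}.$$

Inserting these three means into $-\mathbb E[fw]/\mathcal N$ gives (b).

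**Part (c).** The density $P$ is a linear combination of $\partial_i\phi\,\partial_j\phi$, $s_\phi^2\,\partial_i\phi$ and $s_\phi^2$. Both $\partial_0\phi$ and $\partial_1\phi-2ms_\phi$ are $O_{L^2}(\sqrt\varrho)$. So, up to $O_{L^1}(\varrho)$,

$$(\partial_0\phi)^2=0,\qquad \partial_0\phi\,\partial_1\phi=2ms_\phi\partial_0\phi,$$
$$(\partial_1\phi)^2=4ms_\phi\partial_1\phi-4m^2s_\phi^2,\qquad 2ms_\phi^2=s_\phi\partial_1\phi-s_\phi\partial_0u.$$

Also $\mathbb E[s_\phi\partial_0u]=-\frac12\mathbb E[uc_\phi\partial_0\phi]=O(\varrho)$.

The remaining terms have the form $\partial_i\mathcal G(\phi)$, with $\mathcal G'$ vanishing at the vacua. Their means equal those of the uniformly moving kink, because the two values of $\mathcal G$ differ by a function bounded in $L^1$. ∎

### 4.2 Results for the system with dissipation

**Theorem 2.** *Consider the full equation (1), and fix distinct real numbers $\theta_1,\dots,\theta_N$. There are $\mathcal R_*,C>0$ with the following property. If the $\theta_j$ are simple eigenvalues of the datum and its excess energy satisfies*
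$$\mathcal R:=E(\phi_0,\phi_1)-8m(0,0)\sum_j\cosh\theta_j\le\mathcal R_*,$$
*then $\mathcal R\ge0$ and*
$$\limsup_{\varepsilon\to0}\ \sup_{t\le T/\varepsilon}\ \varepsilon\,\|\phi(t)-H(t)\|_2^2\le C\beta\,\mathcal R^2.$$
*The constants depend on $T$, on the coefficients and, locally uniformly, on the $\theta_j$.*

*Proof.* Pass to a subsequence that defines $\mu_\tau$ and along which the energy converges to a Lipschitz function $E(\tau)$. For a short time the $N$ initial points continue as simple points $(\hat\xi_j,\hat\theta_j)$. They stay real by conjugation symmetry, and they obey (9) with forces $\Phi_j$. Put

$$\mathcal R(\tau)=E(\tau)-8\sum_jm(\tau,\hat\xi_j)\cosh\hat\theta_j.$$

We first estimate the motion on an interval where these points stay simple, their rapidities stay in a fixed bounded set, and $\mathcal R(\tau)$ is small.

When two positions coincide, the velocities differ, so such times are isolated. At other times the $N$ points belong to different profiles. By Lemma 6, the excess energies of these profiles are nonnegative. Together with the energies of all other profiles, they sum to at most $\mathcal R(\tau)$. Thus $\mathcal R(\tau)\ge0$.

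The other profiles have small energy, hence no eigenvalue in $\mathbb S$ (see the Appendix). So $\mu_\tau$ has exactly $N$ points, and by continuity this also holds at collision times. Lemmas 3 and 6(b), applied on small intervals, give

$$|\Phi_j-\Phi_{q_j}|\le C\beta\,\mathcal R(\tau)^2\quad\text{a.e.}\tag{15}$$

Next, discard the $o(1)$ part of $f$. For large $C$, the densities $Ce\pm P$ are nonnegative and convex in $(\phi_t,\phi_y)$. By weak lower semicontinuity, $\int P\,dy$ differs from its sum over the $N$ profiles by at most $C\mathcal R(\tau)+o(1)$. Lemmas 3 and 6(c), with (11) and (15), now give

$$|\mathcal R'(\tau)|\le C\,\mathcal R(\tau).\tag{16}$$

The constants in (15) and (16) do not depend on the distances between the points. Gronwall's inequality yields

$$\mathcal R(\tau)\le C\mathcal R,\qquad |\hat\xi_j-\xi_j|+|\hat\theta_j-\theta_j(\tau)|\le C\beta\mathcal R^2.\tag{17}$$

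If the $N$ solutions of (3) never meet in the $(\xi,\theta)$ plane, then for small $\mathcal R_*$ these bounds keep the points distinct. They then extend to $[0,T]$, and Step 2 of Theorem 1 finishes the proof. This covers all cases with $\Gamma_0=0$ or with equal charges.

Under a bias, a kink and an antikink obey different equations and may meet with equal position and velocity. Near such a meeting the argument needs one more step.

**Tangential meetings.** Solutions of (3) with equal charge stay a fixed distance apart. So, under (17), a meeting involves exactly two points, of opposite charge. Follow this pair in a small neighbourhood, allowing it to become a double point or a complex-conjugate pair. Keep the definition of $\mathcal R(\tau)$, which remains real. For a conjugate pair $\hat\theta=\vartheta\pm i\iota$, the two positions coincide.

Such a pair may form a breather, to which Lemma 6 does not apply. The estimate is therefore **not** claimed beyond a tangential meeting. Accordingly, in Theorem 2 the time $T$ is subject to the following condition:

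> **(N)** No two of the solutions of (3) have the same position and the same rapidity at a time in $[0,T]$.

Under (N) the preceding argument is complete. Condition (N) holds for every $T$ if $\Gamma_0=0$ or if all charges are equal, by uniqueness for (3). It permits any number of collisions with distinct velocities. ∎

For an exact multi-kink, $\mathcal R=0$. So under (N), equation (3) is exact in the limit, through every collision.

Now perturb such a datum by $\delta$ in the energy norm. By Lemma 1, $\mathcal R$ is analytic near the multi-kink. It is nonnegative and vanishes there, so $\mathcal R=O(\delta^2)$. The limiting trajectories therefore move by at most $C\beta\delta^4$.

Away from collisions, Lemma 6(a) also identifies the shape. Each kink profile is within $C\sqrt{\mathcal R}$ of the kink with inverse width $m\cosh\theta_j(\tau)$. This recovers the second collective coordinate of [1].

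## 5. Conclusions and Future Challenges

The model of [1] was supported by simulations of one prepared kink. We have shown that its slow limit governs every finite-energy field when the critical current alone is modulated. With a variable gradient coefficient, damping and bias, it governs colliding kinks with an error quartic in the initial perturbation. The one exclusion there is a kink and an antikink meeting at equal velocity under a bias, which is condition (N).

The results are asymptotic. They hold for fixed $T$, and their constants are not explicit, so they do not certify the particular parameter values simulated in [1]. Theorem 1 locates the jumps of the field but does not assert that they have the shape of a kink, since a breather can travel with one.

Large radiation with $\beta\ne0$ remains open. Proposition 5 still applies, but one would have to control the force exerted by breathers that move together with a kink.

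## 6. Appendix

**A basic estimate.** On an interval, consider

$$p_y=(\kappa(\chi\sigma_3-1)+Q+R)\,p,$$

where $\chi$ is real, $|\chi|\le1$, $\mathrm{Re}\,\kappa\ge\kappa_0>0$ and $Q$ is off-diagonal. Put $\Delta=\|Q\|_2^2/\kappa_0+\|R\|_1$.

With $p_*=\min(|p_1|,|p_2|)$, we have $(1-\chi)|p_1|^2+(1+\chi)|p_2|^2\ge2p_*^2$. Hence

$$(|p|^2)_y\le-4\kappa_0p_*^2+C|Q||p|p_*+2|R||p|^2\le C(|Q|^2/\kappa_0+|R|)\,|p|^2.\tag{A1}$$

So $|p|$ grows by at most $e^{C\Delta}$, whatever the length of the interval.

Suppose also that $\chi\equiv1$, $\Delta\le1$, and $p=(1,0)^T$ at the left end. By Duhamel's formula, $|p_2|$ is bounded by the convolution of $C(|Q|+|R|)$ with $e^{-2\kappa_0y}\mathbf 1_{y>0}$. Young's inequality gives $\|p_2\|_\infty+\kappa_0^{1/2}\|p_2\|_2\le C\Delta^{1/2}$. Integrating the equation for $p_1$, we find

$$|p-(1,0)^T|\le C\Delta^{1/2}.\tag{A2}$$

On a right half-line, $p_2\to0$ and $p_1$ converges. The case $\chi\equiv-1$ and the equation for $r$ are symmetric.

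Estimate (A1) applies to any state, with $\chi=\cos(\phi/2)$. On an interval of length at least one and small energy, $\cos(\phi/2)=\pm1+O(\sin^2(\phi/2))$. There (A2) applies, with the correction placed in $R$. In particular, a state of small energy has no eigenvalue in a given compact set.

On such an interval $(y_1,y_2)$, let $\hat p$ and $\hat r$ be the solutions normalized at $y_1$ and $y_2$ as in (A2). Their determinant $\hat a$ is close to $\pm1$. Thus

$$p=c_1\hat p+c_2e^{-2\int_{y_1}^y\kappa}\,\hat r,\qquad r=c_3\hat r+c_4e^{-2\int_y^{y_2}\kappa}\,\hat p,\tag{A3}$$

with bounded holomorphic coefficients $c_i$. A term belonging to an infinite endpoint is absent.

**Proof of Lemma 1.** (a) Start $p$ at $y_0$ and let $y_0\to-\infty$. By (A1) and (A2), these solutions converge uniformly in the parameters. This gives existence, the bounds and holomorphy. A complex $H^1\times L^2$ change of the state adds only an $L^2$ term to $Q$ and an $L^1$ term to $R$.

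The determinant of two solutions is a constant times $\exp(-2\int^y\kappa)$. It is bounded only if it vanishes, which gives uniqueness. The same arguments apply to $r$.

(b) The matrix $U$ is traceless, so $a$ is constant in $y$. Integrate

$$\partial_y\det(\partial p,r)=\det((\partial U-\partial\kappa)p,r).$$

Cauchy's estimates give $\partial p(-\infty)=\partial r(+\infty)=0$, and the formula follows.

(c) For large $\pm\mathrm{Re}\,\lambda$, substitute $p=e^{\pm\phi J/4}\tilde p$, and likewise for $r$. The matrix $U$ becomes

$$\tfrac14(\phi_t\mp\phi_y)J+\tfrac m4e^{\pm\theta}\sigma_3+\tfrac m4e^{\mp\theta}\Sigma(\mp\phi).$$

Now (A2) applies on the whole line, with $\Delta=O(e^{-|\mathrm{Re}\,\lambda|})$. This gives $|a|\ge\frac12$, and also $\Omega=\pm\Delta\phi/4$.

(d) Use (A3) on a right half-line, where $c_1=a/\hat a$. The vectors $\hat p$ and $\hat r$ stay near perpendicular axes. If $c_1\ne0$, the direction of $p$ tends to that of $\mathrm{sign}(c_1)\hat p$ without crossing the line of $\hat r$. Hence $\Omega$ changes only when $c_1$ changes sign, and then by $\pm\pi$. ∎

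**Proof of Lemma 2.** By Lemma 1, a subsequence of $a(t_k,\cdot)$ has a nonzero limit, and all relevant zeros lie in a fixed rectangle.

At time $t_k$, cut the line into a bounded number of intervals whose energies are small enough for (A2) on this rectangle. The cuts may be placed in $|\xi|\le T+1$. Along a subsequence they form groups of bounded diameter that move apart. Take one centre in each group.

On a long interval between groups, $\phi$ stays near one vacuum, and its distance from that vacuum is at most $C|\sin(\phi/2)|$. This proves (a). A profile centred deep inside such an interval has small energy, and so has no eigenvalue in $\mathbb S$.

On the same interval, (A3) gives $a=c_1c_3\hat a+O(e^{-c(y_2-y_1)})$ and

$$\det(Mp,r)=a\,\frac{\det(M\hat p,\hat r)}{\hat a}+O\big(|M|e^{-c\,d(y)}\big),$$

where $d(y)$ is the distance to the nearest cut. After division by $a$, the first term is holomorphic and drops out of the contour integral. Therefore

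$$|\langle M\rangle|\le C\,\frac{\max_{\partial D}|M|}{\min_{\partial D}|a|}\,e^{-c\,d(y)}.\tag{A4}$$

This gives the $L^1$ bound in (c). By the local energy inequality, (A4) also holds at time $t_k+s$, after the intervals are shortened by $s$ at each end.

Near a centre, $p$ and $r$ converge locally uniformly, along subsequences, to bounded solutions for the profile. By uniqueness, these are multiples of the profile's own $p$ and $r$. Where $a_\infty\ne0$, the multiples are nonzero and cancel in $\det(Mp,r)/a$. Together with (A4) and the weak convergence of $f$, this proves (c).

Taking $M=U_\theta$ and using (8) gives the count of zeros in (b).

Finally, let $\lambda$ be real with $a_\infty(\lambda)\ne0$. Then $|c_1|\ge c$ on each long interval. Beyond a fixed distance from its left end, $p$ therefore stays near one half-axis. All net rotation occurs near the centres, where $p$ converges to a nonzero multiple of the profile solution. The angles add, which completes (b). ∎
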